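\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,bm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\define}{\textbf}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\Gr}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\triple}{{\bm{\tau}}}
\newcommand{\eu}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
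\DeclareMathOperator{\Th}{Th}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[K-theory classes as complete obstructions]{K-theory classes of degeneracy loci as complete obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A degeneracy locus with nonzero class cannot be empty. We prove converses on smooth affine varieties over an algebraically closed field of characteristic zero, for Giambelli--Porteous loci and vexillary loci in a stable range. In expected dimension at most one, the locus can be removed exactly when certain Schur determinants vanish in the Chow ring. In expected dimension two this is false. Under a parity condition, it becomes true again once the determinantal class in connective $K$-theory is added to the list.

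The proofs rest on an algebraic Oka principle for sections of a vector bundle which avoid a subvariety of codimension at least three.
\end{abstract}

\maketitle

\section*{Introduction}

Let $E$ and $F$ be vector bundles of ranks $p\leq q$ on a variety $X$. Is there a map $\phi\colon E\to F$ whose rank is everywhere greater than $r$? The formula of Giambelli and Porteous gives a necessary condition: the Schur determinant $\Delta_\lambda(c(F-E))$ must vanish, where $\lambda$ is the rectangle with $p-r$ rows of length $q-r$. So must $\Delta_\mu(c(F-E))$ for the larger shapes $\mu$ with the same number of rows, and Pragacz showed that these generate all polynomials universally supported on the locus \cite{pragacz}. Hudson, Ikeda, Matsumura, and Naruse \cite{himn} and Anderson \cite{anderson} refined the formula to connective $K$-theory, and this supplies one more necessary condition. We ask when these conditions are sufficient.

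One should take $X$ to be affine, since on a projective variety there may be no nonzero maps at all. The case $E=\OO_X$ is then the splitting problem for projective modules. Suppose $X$ is smooth of dimension $d$ over an algebraically closed field. Murthy proved that a bundle of rank $d$ has a nowhere vanishing section if its top Chern class is zero \cite{murthy}. His conjecture that the same holds in rank $d-1$ was proved for $d\leq 4$ by Asok and Fasel \cite{af}, and in characteristic zero by Asok, Bachmann, and Hopkins \cite{abh}. These theorems concern zero loci of expected dimension $0$ and $1$. The obstruction theory behind the second one depends on the fact that $\AA^q\setminus\{0\}$ is a homogeneous space \cite{morel,ahw}. The matrices of rank greater than $r$ form a single $GL_p\times GL_q$-orbit only when $r=p-1$.

Our purpose is to treat general rank conditions, and to go on to expected dimension two, where $K$-theory becomes essential. Here is a special case. Work in characteristic zero, and suppose $(p-r)(q-r)=d-2\geq 5$, with $r>0$ and $q-p$ odd. Then there is a map $E\to F$ of rank everywhere greater than $r$ if and only if
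\begin{equation}\label{e.intro}
 \det\left(\sum_{m\geq 0}\binom{q-r+m-1}{m}\beta^m\,c_{q-r-i+j+m}(F-E)\right)_{1\leq i,j\leq p-r}=0
\end{equation}
in connective $K$-theory, and the larger Schur determinants vanish in the Chow ring. Condition \eqref{e.intro} cannot be replaced by its specialization at $\beta=0$: in every dimension $d\geq 4$, we construct loci of expected dimension two which cannot be removed, although all of their Chow classes vanish. In expected dimension one we show that the Chow classes do suffice, which extends Murthy's conjecture to degeneracy loci.

The argument has four steps. We first show that if a section can be moved off the degeneracy locus in motivic homotopy theory, then there is an actual section which avoids it. In place of a transitive linear group we use the polynomial shears of Gromov and Winkelmann \cite{gromov,winkelmann}, to which we adapt the patching methods of Quillen, Bass--Connell--Wright, Lindel, and Vorst \cite{quillen,bcw,lindel,vorst}. Next, the suspension theorems of \cite{morel} and \cite{abh} reduce the problem to the vanishing of one stable class. The Kempf--Laksov resolution \cite{kl} then converts this class into an Euler class on a tower of Grassmann bundles. (These two steps are modelled on topological work of Koschorke, Crabb, and Klein--Williams \cite{koschorke,crabb,kw}.) Finally, a calculation with Steenrod squares shows that the Euler class is detected by the determinantal formulas.

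The main result is Theorem~\ref{t.main}. Theorem~\ref{t.euler} identifies the complete obstruction in any expected dimension within the stable range, Theorem~\ref{t.oka} is the Oka principle, and the examples are in Theorem~\ref{t.example}. Corollary~\ref{c.split} is a splitting theorem for projective modules in corank three. We treat only type A, and Remark~\ref{r.hyp} discusses the other restrictions.

\smallskip
\noindent
{\it Conventions.} The ground field $\kk$ is algebraically closed of characteristic zero, and $X$ is a smooth irreducible affine variety of dimension $d$. We write $A^*(X)$ for the Chow ring, $H^{i,j}(X,\Lambda)$ for motivic cohomology, and $CK^*(X)$ for connective $K$-theory, with the sign of $\beta$ as in \cite{anderson}. The results we need from motivic homotopy theory are stated in Appendix~\ref{s.motivic} as Properties (a)--(h).

\section{Vexillary loci}\label{s.loci}

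Fix vector bundles
\[
 E_{p_1}\subseteq\cdots\subseteq E_{p_s}=E \qquad\text{and}\qquad F=F_{q_1}\twoheadrightarrow\cdots\twoheadrightarrow F_{q_s}
\]
on $X$, of the indicated ranks, and integers $0=k_0<k_1<\cdots<k_s$ with $k_i\leq p_i$. We require the numbers $l_i=q_i-p_i+k_i$ to be positive and weakly decreasing, and set $l_{s+1}=0$. The \define{triple} $\triple=(\mathbf{k},\mathbf{p},\mathbf{q})$ assigns to each map $\phi\colon E\to F$ the locus
\[
 \Omega_\triple(\phi)=\{x\in X\,|\,\dim\ker(E_{p_i}\to F_{q_i})\geq k_i\text{ for }1\leq i\leq s\}.
\]
For $k_{i-1}<k\leq k_i$, put $\lambda_k=l_i$ and $c(k)=c(F_{q_i}-E_{p_i})$. The expected codimension and dimension of the locus are
\[
 n=|\lambda| \qquad\text{and}\qquad e=d-n,
\]
and we assume $e\geq 0$. For a sequence $\mu$ of $k_s$ positive integers, let
\[
 \Delta_\mu(c;\beta)=\det\left(\sum_{m\geq0}\binom{\mu_i+m-1}{m}\beta^m\,c_{\mu_i-i+j+m}(i)\right)_{1\leq i,j\leq k_s}
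\]
in $CK^{|\mu|}(X)$, and let $\Delta_\mu(c)\in A^{|\mu|}(X)$ be its value at $\beta=0$.

We say $\triple$ is in the \define{stable range} if
\begin{equation}\label{e.range}
 n\geq e+3 \qquad\text{and}\qquad l_i-l_{i+1}>e\quad\text{for }1\leq i\leq s.
\end{equation}
We say $\triple$ is \define{odd} if, for some $i$ with $k_i<p_i$, the numbers $l_i-l_{i+1}$ and $k_i-k_{i-1}$ have different parity. These are the lengths of the two sides meeting at the $i^{\mathrm{th}}$ corner of $\lambda$.

\begin{thm}\label{t.main}
Let $\triple$ be in the stable range.
\begin{enumerate}[(i)]
\item Suppose $e\leq 1$. There is a map $\phi$ with $\Omega_\triple(\phi)=\emptyset$ if and only if $\Delta_\mu(c)=0$ in $A^*(X)$ for all partitions $\mu\supseteq\lambda$ with $k_s$ parts.
\item Suppose $e=2$ and $\triple$ is odd. There is a map $\phi$ with $\Omega_\triple(\phi)=\emptyset$ if and only if $\Delta_\lambda(c;\beta)=0$ in $CK^n(X)$, and $\Delta_\mu(c)=0$ in $A^*(X)$ for all partitions $\mu\supsetneq\lambda$ with $k_s$ parts.
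\end{enumerate}
\end{thm}

\begin{corollary}\label{c.porteous}
Let $E$ and $F$ have ranks $p\leq q$, let $0\leq r<p$, and let $\triple=(p-r,p,q)$. If $(p-r)(q-r)=d-1\geq 4$, the criterion of {\rm(i)} decides whether some map $E\to F$ has rank everywhere greater than $r$. If $(p-r)(q-r)=d-2\geq5$, with $r>0$ and $q-p$ odd, the criterion of {\rm(ii)} does.
\end{corollary}

\noindent
Indeed, $l_1=q-r\geq\sqrt n>e$ in both cases.

\begin{corollary}\label{c.split}
Let $d\geq 8$ be even, and let $F$ have rank at least $d-1$. Then $F$ is the direct sum of a trivial bundle and a bundle of rank $d-3$ if and only if $c_{d-2}(F)=c_{d-1}(F)=c_d(F)=0$ in $CK^*(X)$.
\end{corollary}

\noindent
Necessity is the Whitney formula. For sufficiency, take $E$ trivial of rank $p=q-d+3$ and $r=p-1$, so that $\lambda=(d-2)$. On an affine variety, every subbundle is a direct summand.

The proof of Theorem~\ref{t.main} takes place on the tower of Grassmann bundles $\pi\colon\Gr\to X$ which parametrizes flags $K_1\subset\cdots\subset K_s$ with $K_i\subseteq E_{p_i}$ of rank $k_i$. Its relative dimension is $g=\sum(k_i-k_{i-1})(p_i-k_i)$. Let $V$ be the total space of $\Hom(E,F)$, let $Z\subseteq V$ be the reduced degeneracy locus of the tautological map, and let $Y=V\setminus Z$. Our problem is to find a section of $Y\to X$.

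The maps which send each $K_i$ to zero in $F_{q_i}$ form a subbundle $\tilde Z\subseteq\pi^*V$. The quotient $\cN=\pi^*V/\tilde Z$ is filtered by the bundles $\Hom(K_i/K_{i-1},F_{q_i})$, so its rank is $n+g$. Its zero section defines an \define{Euler class} in stable cohomotopy,
\[
 \eu(\cN)\in[\one_\Gr,\Th(\cN)]_{\SH(\Gr)},
\]
which maps to $\ctop(\cN)$ in any oriented cohomology theory.

\begin{thm}\label{t.euler}
Let $\triple$ be in the stable range, with $e\geq 0$ arbitrary. There is a map $\phi$ with $\Omega_\triple(\phi)=\emptyset$ if and only if $\eu(\cN)=0$.
\end{thm}

We need two lemmas about $\Gr$. The projection $f\colon\tilde Z\to Z$ is proper and surjective. Let $D\subseteq Z$ be the closed set where $\dim\ker(E_{p_i}\to F_{q_i})>k_i$ for some $i$, and let $\tilde D=f^{-1}D$.

\begin{lemma}\label{l.small}
The map $f$ is an isomorphism over $Z\setminus D$, and the codimension of $\tilde D$ in $\tilde Z$ is at least $1+\min_i(l_i-l_{i+1})$. In particular, $Z$ has codimension $n$ in $V$.
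\end{lemma}

\begin{proof}
Over $Z\setminus D$ the kernels are subbundles, and they define the inverse of $f$. At a point of $\tilde D$ there is, for some $i$, a line $L\subseteq E_{p_i}/K_i$ which maps to zero in $F_{q_i}$. Let $j>i$ be the least index with $L\subseteq K_j/K_i$, taking $j=s+1$ if there is none. We count triples $(K_\bullet,L,\phi)$ by choosing $K_1,\ldots,K_i$, then $L$, then the rest of the flag, and then $\phi$.

The choice of $L$ adds $p_i-k_i-1$ parameters. If $j=s+1$, it imposes $q_i$ new linear conditions on $\phi$. If $j\leq s$, then $K_j$ must contain both $K_{j-1}$ and $L$, which removes $p_j-k_j$ parameters, and there are $q_i-q_j$ new conditions on $\phi$. In both cases the triples have dimension at most $\dim\tilde Z-(l_i-l_j+1)$.
\end{proof}

Let $\nu=(\nu^{(1)},\ldots,\nu^{(s)})$ be a concatenation of partitions, where $\nu^{(i)}$ has $k_i-k_{i-1}$ parts, some possibly zero. Write $s_\nu=\prod_i s_{\nu^{(i)}}((K_i/K_{i-1})^*)$ for the corresponding product of Schur classes in $A^*(\Gr)$.

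\begin{lemma}\label{l.push}
We have $\pi_*\ctop(\cN)=\Delta_\lambda(c;\beta)$ in $CK^*(X)$, and $\pi_*(s_\nu\cdot\ctop(\cN))=\Delta_{\lambda+\nu}(c)$ in $A^*(X)$.
\end{lemma}

\begin{proof}
The fibers of $Z\to X$ are matrix Schubert varieties \cite{fulton}, so $Z$ has rational singularities and $f_*[\tilde Z]=[Z]$ in $CK^*(V)$. The left side is the pullback of $\pi_*\ctop(\cN)$, and the right side is the pullback of $\Delta_\lambda(c;\beta)$, by \cite[Theorem~1]{anderson}. Since $CK^*(X)\cong CK^*(V)$, the first formula follows.

For the second, we use the raising operator calculation of \cite[\S1]{anderson}. Refine $K_\bullet$ to a complete flag $S_1\subset\cdots\subset S_{k_s}$, and let $t_k=-c_1(S_k/S_{k-1})$. For $k_{i-1}<k\leq k_i$, set $p(k)=p_i$, $q(k)=q_i$, and $\alpha_k=\nu_k+k_i-k$. The monomial $t^\alpha$ pushes forward to $s_\nu$ on $\Gr$. Moreover,
\begin{align*}
 t^\alpha\cdot\ctop(\cN)&=\prod_k c_{q(k)+\alpha_k}(F_{q(k)}-S_k/S_{k-1})\\
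 &=\det\big(c_{q(k)+\alpha_k-k+j}(F_{q(k)}-S_k)\big)_{k,j},
\end{align*}
because multiplication by $t_k$ raises the index of the $k^{\mathrm{th}}$ factor in the product. Pushing forward along $\PP(E_{p(k)}/S_{k-1})$ replaces $S_k$ by $E_{p(k)}$ and lowers the indices in row $k$ by $p(k)-k$. Since $q(k)+\alpha_k-p(k)+k=\lambda_k+\nu_k$, we obtain $\Delta_{\lambda+\nu}(c)$.
\end{proof}

A map $\phi$ with empty degeneracy locus gives a nowhere vanishing section of $\cN$, so $\eu(\cN)$ and $\ctop(\cN)$ vanish. With Lemma~\ref{l.push}, this proves the ``only if'' parts of Theorems~\ref{t.main} and~\ref{t.euler}.

\section{An Oka principle}\label{s.oka}

In this section $V$ is any vector bundle on $X$, and $Z\subseteq V$ is a reduced closed subscheme. We assume that, Zariski-locally on $X$, there are trivializations identifying $(V,Z)$ with $X\times(\AA^N,Z_0)$, where $Z_0\subseteq\AA^N$ has codimension at least $3$. Put $Y=V\setminus Z$. For an $\OO(X)$-algebra $R$, let $Y(R)$ be the set of $X$-morphisms $\Spec R\to Y$.

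\begin{thm}\label{t.oka}
For every smooth $\OO(X)$-algebra $R$, the simplicial set $Y(R[\Delta^\bullet])$ is weakly equivalent to the space of motivic maps $\Spec R\to Y$ over $X$. In particular, if $Y\to X$ has a section in the motivic homotopy category over $X$, then it has a section.
\end{thm}

We begin by defining a group of automorphisms which is well suited to patching. A \define{family} is an automorphism $\Gamma$ of $V\times\AA^m$ over $X\times\AA^m$, for some $m$, which is the identity on $V\times\{0\}$ and on $Z\times\AA^m$. It need not be linear. Let $\EE(R)$ be the set of all specializations $\Gamma(r)$ of families, with $r\in R^m$. Families can be inverted, and they can be composed using disjoint sets of variables, so $\EE(R)$ is a group. It is functorial in $R$ and acts on $Y(R)$. We write $y\sim y'$ for points in the same orbit.

\begin{lemma}\label{l.dilate}
Let $\Gamma$ be a family. For $j\gg0$ there is a family $\Theta$, in variables $(h,x,x')$, such that
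\[
 \Theta(h,x,x')=\Gamma\left(\frac{x+h^jx'}{h}\right)\circ\Gamma\left(\frac{x}{h}\right)^{-1}
\]
where $h\neq0$. Similarly, if $\Gamma$ is a family over a principal open set $\{a\neq0\}$ of $X$, then $\Gamma(a^jx)$ extends to a family over $X$ for $j\gg 0$.
\end{lemma}

\begin{proof}
The automorphism $\Gamma(x+x')\Gamma(x)^{-1}$ changes each of finitely many generators of $\OO(V)$ by a polynomial in $(x,x')$. These polynomials have coefficients in the ideal of $Z$, and they vanish at $x'=0$. The same holds for the inverse. Substituting $(x/h,\,h^{j-1}x')$ therefore introduces no denominators when $j$ is large. The second claim is proved in the same way.
\end{proof}

Since $h$ is one of the variables of $\Theta$, it can be specialized to any element of any algebra. This gives the two patching statements we need.

\begin{lemma}\label{l.patch}
\begin{enumerate}[(i)]
\item Let $R\to R'$ be a map of $\OO(X)$-algebras, and let $h\in R$ be such that $R\to R'/hR'$ is surjective. Every $\gamma\in\EE(R'_h[t])$ with $\gamma(0)=1$ factors as $\gamma_2\gamma_1$, where $\gamma_1\in\EE(R_h[t])$, $\gamma_2\in\EE(R'[t])$, and $\gamma_1(0)=\gamma_2(0)=1$.
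\item Let $R$ be a domain and $y\in Y(R[t])$. If $y\sim y(0)$ over $R_{\mathfrak m}[t]$ for every maximal ideal $\mathfrak m$, then $y\sim y(0)$ over $R[t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $R\to R'/h^jR'$ is surjective for all $j$. Replacing $h$ by a power, write $\gamma=\Gamma(r'/h)$ with $r'\in R'[t]^m$. Then write $r'=r+h^jr''$ with $r\in R[t]^m$. We have $\gamma=\gamma_2\gamma_1$ for $\gamma_2=\Theta(h,r,r'')$ and $\gamma_1=\Gamma(r/h)$. Now replace these factors by $\gamma_2\gamma_2(0)^{-1}$ and $\gamma_1(0)^{-1}\gamma_1$.

(ii) The elements $b\in R$ such that $y(t+bu)\sim y(t)$ over $R[t,u]$ form an ideal $J$. Given $\mathfrak m$, we can write $y=\Gamma(r(t)/h)\,y(0)$ with $r\in R[t]^m$ and $h\notin\mathfrak m$. Since $r(t+h^ju)=r(t)+h^jr'(t,u)$ for some $r'\in R[t,u]^m$, we get
\[
 y(t+h^ju)=\Theta\big(h,r(t),r'(t,u)\big)\,y(t).
\]
So $h^j\in J$, and it follows that $J=R$. Take $b=1$ and set $t=0$.
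\end{proof}

\begin{proposition}\label{p.lift}
Let $R$ be a smooth $\OO(X)$-algebra and $y\in Y(R[t])$. Then $y=\gamma\cdot y(0)$ for some $\gamma\in\EE(R[t])$ with $\gamma(0)=1$.
\end{proposition}

\begin{proof}
It suffices to prove $y\sim y(0)$, since we can then replace $\gamma$ by $\gamma\gamma(0)^{-1}$. In the first three cases we take $X=\Spec\kk$, so $Z\subseteq V=\AA^N$, and we fix a point $z\in Y(\kk)$.

\medskip
\noindent
{\bf Basic case.} We show that $Y(R)$ is a single orbit when $R$ is local. For the moment, let $R$ be any $\kk$-algebra.

Call a nonzero vector $v$ {\em admissible} if its point at infinity does not lie in the projective closure of $Z$. For admissible $v\in\kk^N$, the cylinder $Z_v=Z+\AA^1v$ is closed, of codimension at least $2$. Its ideal is generated by polynomials $f_1,\ldots,f_m$ which are invariant under translation along $v$. The shears
\[
 w\mapsto w+\Big(\sum x_if_i(w)\Big)v
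\]
form a family. If $y\in Y(R)$ avoids $Z_v$, the $f_i(y)$ generate the unit ideal, so $y\sim y+rv$ for all $r\in R$.

Fix an admissible basis $v_1,\ldots,v_N$. Given $y\in Y(R)$, write $z-y=\sum r_iv_i$, and put $y_i=y+r_1v_1+\cdots+r_iv_i$. For admissible $v$, let $B_v\subseteq\Spec R$ be the closed set where
\[
 y\in Z_v,\quad\text{or}\quad z\in Z_v,\quad\text{or}\quad y_{i-1}+v\in Z_{v_i}\text{ for some }i.
\]
Over any $R$-algebra whose spectrum misses $B_v$, we have
\begin{equation}\label{e.chain}
 y\sim y+v\sim y_1+v\sim\cdots\sim y_N+v=z+v\sim z.
\end{equation}
For a fixed geometric point $\xi$ of $\Spec R$, the vectors $v$ with $\xi\in B_v$ lie in a closed set of codimension at least $2$. Indeed, they lie in the cone over $Z-y(\xi)$, in the cone over $Z-z$, or in a translate of some $Z_{v_i}$.

If $R$ is local, choose $v\in\kk^N$ so that $B_v$ misses the closed point. Then $B_v$ is empty, and $y\sim z$.

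\medskip
\noindent
{\bf Polynomial case.} Next we show that $Y(L[t_1,\ldots,t_m])$ is a single orbit for every field $L\supseteq\kk$, by induction on $m$. The case $m=0$ has been done.

Given $y$, consider the sets $B_v\subseteq\AA^m_L$. By the codimension estimate, any line in $\AA^m$, defined over any extension of $L$, misses $B_v$ for general $v\in\kk^N$. The lines which miss a given $B_v$ form a constructible subset of the variety of lines. By noetherian induction, there is a finite set of vectors $v$ such that every line misses one of the corresponding sets $B_v$, each of which is a proper closed subset. After a linear change of coordinates, all of these sets are finite over $R=L[t_1,\ldots,t_{m-1}]$.

Let $\mathfrak m$ be a maximal ideal of $R$. The vertical line over $\mathfrak m$ misses one of the $B_v$, and by finiteness so does all of $\Spec R_{\mathfrak m}[t_m]$. By \eqref{e.chain} we have $y\sim z$ over $R_{\mathfrak m}[t_m]$, and hence also $y\sim y|_{t_m=0}$. Lemma~\ref{l.patch}(ii) gives $y\sim y|_{t_m=0}$ over $R[t_m]$, and the induction is complete.

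\medskip
\noindent
{\bf Main case.} We prove $y\sim y(0)$ for every regular domain $R$ essentially of finite type over $\kk$, by induction on $\dim R$. Dimension zero is covered by the polynomial case. By Lemma~\ref{l.patch}(ii) we may assume $R$ is local, and by the basic case we may assume $y(0)=z$.

By Lindel's theorem on \'etale neighborhoods \cite{lindel}, there is a flat local inclusion $R_0\subseteq R$, where $R_0$ is a localization of a polynomial ring $S$ over a field containing $\kk$, and a nonzero nonunit $h\in R_0$ with $R_0/hR_0=R/hR$. Note that $R\cap(R_0)_h=R_0$. Since $\dim R_h<\dim R$, we have $y=\gamma z$ over $R_h[t]$, with $\gamma(0)=1$. Factor $\gamma=\gamma_2\gamma_1$ by Lemma~\ref{l.patch}(i). The point
\[
 y'=\gamma_2^{-1}y=\gamma_1z
\]
has coordinates in $R_0[t]$, avoids $Z$ by faithful flatness, and satisfies $y'(0)=z$.

This point is defined over $S_b[t]$, for some $b\in S$ which is a unit in $R_0$. For large $j$, the point $y'(b^jt)$ has coordinates in $S[t]$ and is congruent to $z$ modulo $b$. It therefore lies in $Y(S[t])$, and it is equivalent to $z$ by the polynomial case. Substituting $t/b^j$ for $t$ gives $y'\sim z$, so $y\sim z$.

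\medskip
\noindent
{\bf General case.} Let $X$ be arbitrary. We may treat the components of $\Spec R$ separately. Each $\Spec R_{\mathfrak m}$ maps into a principal open set over which $(V,Z)$ is trivial. By the second part of Lemma~\ref{l.dilate}, the group $\EE(R_{\mathfrak m}[t])$ contains the specializations of all families for $(\AA^N,Z_0)$. The main case and Lemma~\ref{l.patch}(ii) now finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.oka}]
Write $S(R)=Y(R[\Delta^\bullet])$. Let $R\to R'$ be an \'etale map of smooth $\OO(X)$-algebras with $R/hR=R'/hR'$. Then $S(R)$ is the fiber product of $S(R_h)$ and $S(R')$ over $S(R'_h)$. By Property (a), we must show that it is also the homotopy fiber product.

Let $P(R)$ be the simplicial group of elements $\gamma\in\EE(R[\Delta^\bullet][t])$ with $\gamma(0)=1$. Rescaling $t$ contracts it. It acts on $S(R)$ through $\gamma(1)$. Identify $\Delta^m$ with $\AA^m$, with a vertex at the origin, and apply Proposition~\ref{p.lift} to $y(tx)$. This shows that every simplex $y(x)$ lies in the orbit of a vertex. So $S(R)$ is a disjoint union of coset spaces of $P(R)$, and in particular it is a Kan complex.

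We use the following observation twice. Suppose $Q\to B$ is equivariant for a simplicial group $H$, where $B$ is the orbit of a vertex whose fiber is a Kan complex. Then $Q\to B$ is a Kan fibration, since its pullback along the surjection $H\to B$ is a product.

First, abbreviate $P=P(R'_h)$ and $S=S(R'_h)$. The map $P\times S\to S\times S$ given by $(\gamma,y)\mapsto(y,\gamma y)$ is equivariant for $P\times P$, acting by $(\gamma_1,\gamma_2)\cdot(\gamma,y)=(\gamma_2\gamma\gamma_1^{-1},\gamma_1y)$. Its fiber over a vertex $(y,y)$ is the stabilizer of $y$, and it is empty over a product of distinct orbits. So it is a fibration. As $P$ is contractible, $P\times S$ is a path object for $S$. The homotopy fiber product is therefore
\[
 Q=\{(y_1,\gamma,y_2)\in S(R_h)\times P\times S(R')\,|\,\gamma y_1=y_2\}.
\]

Second, the projection $Q\to P$ is equivariant for $P(R_h)\times P(R')$, which acts transitively on $P$ by Lemma~\ref{l.patch}(i). The fiber over $1$ is $S(R)$. Thus $Q\to P$ is a fibration with contractible base, and $S(R)\to Q$ is a weak equivalence.
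\end{proof}

\section{The Euler class}\label{s.euler}

We return to the notation of \S\ref{s.loci}. Trivializing the two flags of bundles identifies $V$, $Z$, $Y$, and $\Gr$, locally on $X$, with products. We denote their fibers by a subscript $0$.

For a proper map $w\colon W\to V$, define
\[
 T(W)=\rho_\#w_*\one_W\in\SH(X),
\]
where $\rho\colon V\to X$ is the projection. This is contravariant in $W$. We have $T(V)=\one_X$ by homotopy invariance, and $T(Z)=\Sigma^\infty(V/Y)$ by localization. Restriction from $V$ to $Z$ defines a class
\[
 o\in[\one_X,T(Z)].
\]
Theorem~\ref{t.euler} follows from the next two propositions, each of which uses one half of \eqref{e.range}.

\begin{proposition}\label{p.stable}
Suppose $n\geq e+3$. If $o=0$, then $Y\to X$ has a section.
\end{proposition}

\begin{proof}
Let $Q=\Omega^\infty\Sigma^\infty$ denote $\PP^1$-stabilization. The pushout square defining $V/Y$ gives a map of motivic spaces over $X$,
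\[
 Y\to\Pi:=V\times_{Q(V/Y)}X.
\]
Since $V\simeq X$, a section of $\Pi$ is a nullhomotopy of $o$. So $\Pi$ has a section.

Locally on $X$, the map $Y\to\Pi$ is pulled back from $\kk$. After we choose a point of $Y_0$, the space $V_0/Y_0$ becomes the simplicial suspension $\Sigma Y_0$, and the map becomes
\[
 Y_0\to\Omega\Sigma Y_0\to\Omega Q\Sigma Y_0.
\]
All three spaces are connected. By Property (b), $Y_0$ is $(n-2)$-connected, and the first map has $(2n-4)$-connected fiber. Stratify $Z_0$ by smooth subvarieties with trivial normal bundles. By homotopy purity, $V_0/Y_0$ is then an iterated cofiber extension of spaces $S^{2m,m}\wedge W_+$ with $m\geq n$. By Property (c), the second map has $(2n-3)$-connected fiber.

Now restrict to the small Nisnevich site of $X$. The fiber of $Y\to\Pi$ over the given section is a $(2n-4)$-connected sheaf of spaces, and $2n-4\geq d-1$. By Property (d), it has a global section. Thus $Y$ has a motivic section, and since $n\geq 3$, Theorem~\ref{t.oka} applies.
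\end{proof}

\begin{proposition}\label{p.resolve}
Suppose $l_i-l_{i+1}>e$ for all $i$. If $\eu(\cN)=0$, then $o=0$.
\end{proposition}

\begin{proof}
For a closed subset $W\subseteq\pi^*V$, Property (e) gives
\[
 T(W)\cong\pi_*\Sigma^\infty\big(\pi^*V/(\pi^*V\setminus W)\big).
\]
In particular $T(\pi^*V)=\pi_*\one_\Gr$ and $T(\tilde Z)=\pi_*\Th(\cN)$. The map $\tilde Z\to V$ factors through both $Z$ and $\pi^*V$. Comparing the two factorizations shows that
\begin{equation}\label{e.compare}
 [\one_X,T(Z)]\to[\one_X,T(\tilde Z)]=[\one_\Gr,\Th(\cN)]
\end{equation}
takes $o$ to $\eu(\cN)$. We show that \eqref{e.compare} is injective.

By descent for abstract blowups, the fiber of $T(Z)\to T(\tilde Z)$ is also the fiber of $T(D)\to T(\tilde D)$. It is locally pulled back from $\kk$, so we can estimate its connectivity there. By Lemma~\ref{l.small}, $\tilde D$ has codimension at least $e+2$ in $\tilde Z$. Hence $D_0$ has codimension at least $d+2$ in $V_0$, and $\tilde D_0$ has codimension at least $d+2+g$ in $\Gr_0\times V_0$.

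Stratify these two sets by smooth subvarieties on which the normal bundles, and the tangent bundle $T_\pi$ of $\Gr_0$, are trivial. By purity and the isomorphism $\pi_*\cong\pi_\#\Sigma^{-T_\pi}$, both $T(D_0)$ and $T(\tilde D_0)$ are iterated extensions of spectra $\Sigma^{2m,m}\Sigma^\infty W_+$ with $m\geq d+2$. The fiber is therefore $(d+1)$-connective. By Property (d), it receives no nonzero map from $\one_X$.
\end{proof}

\section{Chern class criteria}\label{s.detect}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Assume the classes listed in the theorem vanish. By Theorem~\ref{t.euler}, it suffices to show $\eu(\cN)=0$. Let $a=n+g$ be the rank of $\cN$, and let $M\in\SH(\kk)$ be the Thom spectrum of the virtual bundle $-\cN$ on $\Gr$. Then $\eu(\cN)\in[M,\one]$, and we study this group through the slice filtration $f_\bullet\one$ of the sphere.

The classes $s_\nu$, where the parts of $\nu^{(i)}$ are at most $p_i-k_i$, restrict to a basis of $A^*(\Gr_0)$, and the intersection pairing on $\Gr_0$ is perfect. The Thom isomorphism and the Grassmann bundle theorem therefore give, for any abelian group $\Lambda$,
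\begin{equation}\label{e.split}
\begin{split}
 [M,\Sigma^{i,j}H\Lambda]&=H^{2a+i,\,a+j}(\Gr,\Lambda)\\
 &\cong\bigoplus_\nu H^{2n+2|\nu|+i,\;n+|\nu|+j}(X,\Lambda),
\end{split}
\end{equation}
by $x\mapsto(\pi_*(s_\nu x))_\nu$. Since $2n>d$, Property (h) shows that
\begin{equation}\label{e.vanish}
 \text{the $\nu$-summand is zero if $\Lambda$ is finite, $i\geq0$, and $|\nu|+j\geq e$.}
\end{equation}

By Lemma~\ref{l.push}, the components of $\ctop(\cN)\in A^a(\Gr)$ under \eqref{e.split} are the classes $\Delta_{\lambda+\nu}(c)$. If $|\nu|>e$, they vanish for dimension reasons. If $|\nu|\leq e$, then $\lambda+\nu$ is a partition by \eqref{e.range}, and they vanish by hypothesis. So $\eu(\cN)$ maps to zero in $[M,s_0\one]=A^a(\Gr)$.

By Property (f) and \eqref{e.vanish}, we have $[M,s_j\one]=0$ for all $j\geq\max(e,1)$. By Property (g) and descending induction,
\begin{equation}\label{e.tail}
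 [M,f_j\one]=0\qquad\text{for }j\geq\max(e,1).
\end{equation}

\medskip
\noindent
{\bf Dimension at most one.} The class $\eu(\cN)$ lifts to $[M,f_1\one]$, which is zero by \eqref{e.tail}. This proves (i).

\medskip
\noindent
{\bf Dimension two.} By \eqref{e.tail}, it suffices to show that $\eu(\cN)$ vanishes in $[M,\one/f_2]$. By Property (f), there is an exact sequence
\[
 H^{2a-1,a}(\Gr,\ZZ)\xrightarrow{\;\partial\;}H^{2a+1,a+1}(\Gr,\ZZ/2)\to[M,\one/f_2]\to A^a(\Gr).
\]
Here $\partial x=\Sq^2x+c_1(\cN)\,x$, where the second term comes from the action of $\Sq^2$ on the Thom class, and we suppress reduction modulo $2$. So $\eu(\cN)$ is the image of some $y\in H^{2a+1,a+1}(\Gr,\ZZ/2)$, and we must show that $y$ lies in the image of $\partial$. By \eqref{e.split} and \eqref{e.vanish},
\[
 \pi_*\colon H^{2a+1,a+1}(\Gr,\ZZ/2)\to H^{2n+1,n+1}(X,\ZZ/2)
\]
is an isomorphism. It is therefore enough to show that $\pi_*y$ lies in the image of $\pi_*\partial$.

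We first use the $K$-theory class. Let $\delta$ be the integral Bockstein. By Property (f), the image of $\ctop(\cN)$ in $(\kgl/f_2)^{2a,a}(\Gr)$ comes from $\delta y\in A^{a+1}(\Gr)$. The slice filtration of $\kgl$ consists of $\kgl$-modules, so it is compatible with $\pi_*$. By Lemma~\ref{l.push}, in the exact sequence
\[
 H^{2n-1,n}(X,\ZZ)\xrightarrow{\;\delta\Sq^2\;}A^{n+1}(X)\to(\kgl/f_2)^{2n,n}(X),
\]
the class $\delta\pi_*y$ maps to the image of $\Delta_\lambda(c;\beta)$, which is zero. So $\delta\pi_*y=\delta\Sq^2b$ for some $b\in H^{2n-1,n}(X,\ZZ)$, and hence
\begin{equation}\label{e.y}
 \pi_*y=\Sq^2b+b' \qquad\text{for some }b'\in H^{2n+1,n+1}(X,\ZZ).
\end{equation}

Next we use parity. On $\Gr_0$, let $h_i=c_1(K_i^*)$. The classes $h_i$ with $k_i<p_i$ form a basis of $A^1(\Gr_0)$, and the others are zero. The tangent bundle $T_\pi$ is filtered by the bundles $\Hom(K_i/K_{i-1},E_{p_i}/K_i)$, so on $\Gr_0$ we have
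\[
 c_1(\cN)-c_1(T_\pi)=\sum_{i=1}^s\big((l_i-l_{i+1})-(k_i-k_{i-1})\big)\,h_i.
\]
Since $\triple$ is odd, there is a class $\kappa\in A^{g-1}(\Gr)$ whose restriction to $\Gr_0$ has odd intersection number with this divisor. Extend the notation $\partial=\Sq^2+c_1(\cN)$ to all degrees. Wu's formula says that $\Sq^2\kappa=c_1(T_\pi)\,\kappa$ on $\Gr_0$. (The topological formula applies, since $A^*(\Gr_0)$ is generated by Chern classes and agrees with the cohomology of the complex tower.) Therefore
\[
 \pi_*(\partial\kappa)=1\quad\text{in }A^0(X)/2.
\]
Choose also $\omega\in A^g(\Gr)$ with $\pi_*\omega=1$, and let $\theta\in A^1(X)$ be an integral lift of $\pi_*(\partial\omega)$.

On reductions of integral classes, $\Sq^2$ obeys the Leibniz rule \cite{voevodsky}. Since $\pi_*\kappa=0$, the projection formula gives
\[
 \pi_*\partial(\omega\cdot\pi^*b)=\Sq^2b+\theta b\qquad\text{and}\qquad\pi_*\partial(\kappa\cdot\pi^*b'')=b''
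\]
for any $b''\in H^{2n+1,n+1}(X,\ZZ)$. Take $b''=b'-\theta b$ and add the two equations. By \eqref{e.y}, the sum is $\pi_*y$. This proves (ii).
\end{proof}

\begin{remark}\label{r.torsion}
The class $\delta\pi_*y$ is killed by $2$. So if the group $A^{d-1}(X)$ of one-cycles has no $2$-torsion, then \eqref{e.y} holds with $b=0$, and the Chow classes suffice in (ii).
\end{remark}

\begin{remark}\label{r.hyp}
If $e=2$ and $\triple$ is not odd, the proof shows that there is exactly one obstruction beyond the Chow classes, namely the class of $\pi_*y$ in the cokernel of $\pi_*\partial$. We do not claim that $K$-theory detects it. Mohan Kumar's stably trivial but nontrivial bundles of rank $2$ on fourfolds \cite{mk} suggest that it does not, although they lie outside the stable range. We have not determined whether the inequalities \eqref{e.range} are sharp.
\end{remark}

\section{Loci which the Chow ring does not detect}\label{s.example}

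In this section $\kk=\CC$, and $K(X)$ is the Grothendieck ring.

\begin{thm}\label{t.example}
For every $d\geq4$, there is a smooth affine variety $X$ of dimension $d$ and a vector bundle $F$ of rank $q\geq d-1$ with the following property. Let $E$ be trivial of rank $p=q-d+3$, and let $\triple=(1,p,q)$, so $\lambda=(d-2)$. Then $\Delta_\mu(c)=0$ in $A^*(X)$ for all one-part partitions $\mu\supseteq\lambda$, but $\Delta_\lambda(c;-1)\neq0$ in $K(X)$. In particular, every map $E\to F$ drops rank somewhere.
\end{thm}

\noindent
For even $d\geq8$, these triples are odd and in the stable range.

We use hypersurfaces whose subvarieties have highly divisible classes. The next lemma is a $K$-theoretic version of an argument of Koll\'ar \cite{kollar}. Complements of hypersurfaces of this kind were used to study vector bundles by Asok, Fasel, and Hopkins \cite{afh}.

\begin{lemma}\label{l.kollar}
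Let $P$ be a product of projective spaces, of dimension $d\geq2$, and let $N\geq1$. There is an ample hypersurface $H\subseteq P$ such that every coherent sheaf supported on $H$ has class in $N\cdot K(P)+\ZZ[\pt]$.
\end{lemma}

\begin{proof}
Let $N'=N\cdot(d!)^d$, and let $\psi\colon P\to P$ raise all homogeneous coordinates to the power $t=N'\cdot d!$. Since $N'$ divides $\binom ti$ for $1\leq i\leq d$, the pullback $\psi^*$ takes classes of rank zero into $N'K(P)$. The Euler pairing on $K(P)$ is perfect, so by the projection formula,
\[
 \psi_*\alpha\equiv\chi(\alpha)\,[\pt]\pmod{N'}\qquad\text{for all }\alpha\in K(P).
\]

Let $H'$ be a general hypersurface of degree $d$ in each factor. Any $d+1$ distinct points impose independent conditions on such hypersurfaces, and the $(d+1)$-tuples lying in a common fiber of $\psi$ depend on at most $d$ parameters. So $H'$ meets each fiber of $\psi$ in at most $d$ points. Take $H=\psi(H')$.

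A subvariety $W\subseteq H$ is the image of a subvariety $W'\subseteq H'$, under a map of some degree $m\leq d$. The difference $\psi_*[\OO_{W'}]-m[\OO_W]$ is a combination of classes of smaller subvarieties of $W$. By induction on dimension, $(d!)^{\dim W}[\OO_W]$ lies in $N'K(P)+\ZZ[\pt]$. The lemma follows, since $K(P)/\ZZ[\pt]$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.example}]
We use Grothendieck's operations $\gamma^i$. At $\beta=-1$, the Chern classes of $F$ are $c_i(F)=(-1)^i\gamma^i([F^*]-q)$. On an affine variety, every class of rank zero has the form $[F^*]-q$, with $q$ as large as we like. So it suffices to find $X$ and a class $\xi\in K(X)$ of rank zero such that
\[
 \gamma^{d-2}\xi\neq0,\qquad\gamma^i\xi=0\ \text{ for }i>d-2,
\]
and the Chern classes of $\xi$ in $A^i(X)$ vanish for $i\geq d-2$.

\medskip
\noindent
{\bf Basic case.} Let $d=4$. By Lemma~\ref{l.kollar} with $N=2$, there is a hypersurface in $\PP^4$ on which every curve has even degree. A very general hypersurface $H_1$ of the same degree is smooth, and it has the same property, by specialization of one-cycles. Let $2I$ be the greatest common divisor of the degrees of curves on $H_1$, and let $X_1=\PP^4\setminus H_1$. Then $A^3(X_1)=\ZZ/2I$ and $A^4(X_1)=0$.

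Let $\ell\in K(\PP^4)$ be the class of a line. The Picard group of $H_1$ is generated by a hyperplane section. So the kernel of $K(\PP^4)\to K(X_1)$ is spanned by $[\OO_{H_1}]$, the class of a hyperplane section of $H_1$, the class $2I\ell$, and $[\pt]$. It follows that $\ell$ has order $2I$ in $K(X_1)$, and $\xi_1=I\ell$ has order $2$.

The Chow-theoretic Chern classes of $\xi_1$ all vanish, because $c_1(\ell)=c_2(\ell)=0$ and $c_3(\ell)$ is twice the class of a line. Modulo $[\pt]$, the $j^{\mathrm{th}}$ Adams operation multiplies $\ell$ by $j^3$, and $\ell^2=0$. Computing in the torsion-free ring $K(\PP^4)/\ZZ[\pt]$, we find $\gamma^2\ell=-3\ell$, $\gamma^3\ell=2\ell$, and $\gamma^i\ell=0$ for $i>3$. Therefore
\[
 \sum_i\gamma^i(\xi_1)\,t^i=1+\xi_1t+\xi_1t^2
\]
in $K(X_1)[t]$, as required.

\medskip
\noindent
{\bf General case.} Let $d=4+m$, and let $N$ be the order of the torsion subgroup of $K(X_1)$. Choose $H\subseteq\PP^4\times\PP^m$ as in Lemma~\ref{l.kollar}, and set
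\[
 X=(X_1\times\PP^m)\setminus H.
\]
This is affine, being the complement of an ample divisor. The class of a point is zero on $X_1\times\PP^m$, so $K(X)$ surjects onto
\[
 K(X_1\times\PP^m)/N=\bigoplus_{i=0}^m\big(K(X_1)/N\big)\cdot x^i,\qquad x=[\OO_{\PP^m}(1)]-1.
\]
By the choice of $N$, the class $\xi_1x^m$ is nonzero in this quotient. Put $\xi=\xi_1+mx$. Its Chern classes in $A^i(X)$ vanish for $i>m$, while
\[
 \sum_i\gamma^i(\xi)\,t^i=(1+\xi_1t+\xi_1t^2)(1+xt)^m
\]
has degree $m+2=d-2$ and leading coefficient $\xi_1x^m\neq0$.
\end{proof}

\appendix
\section{Motivic homotopy theory}\label{s.motivic}

We collect the results quoted above. A space is {\em $m$-connected} if its homotopy sheaves are trivial in degrees at most $m$, and a spectrum is {\em $m$-connective} if they vanish in degrees less than $m$. For motivic spaces these are the $\AA^1$-homotopy sheaves. We write $f_j$ and $s_j$ for the effective covers and slices in $\SH(\kk)$, and $H\Lambda$ for the motivic Eilenberg--Mac\,Lane spectrum.

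\begin{enumerate}[(a)]
\item {\it Affine representability} \cite[\S2.1]{ahw}. Let $Y$ be a smooth $X$-scheme, and let $S(R)=Y(R[\Delta^\bullet])$. Suppose that $S(R)$ is the homotopy fiber product of $S(R_h)$ and $S(R')$ over $S(R'_h)$, for every \'etale map $R\to R'$ of smooth $\OO(X)$-algebras and every $h\in R$ with $R/hR=R'/hR'$. Then $S(R)$ computes the space of motivic maps $\Spec R\to Y$ over $X$.

\medskip
\item {\it Simplicial suspension.} The complement of a closed set of codimension $n\geq2$ in affine space is $(n-2)$-connected \cite[Theorem~4.1]{ad}. If a pointed motivic space $W$ is $(m-1)$-connected, with $m\geq2$, then the fiber of $W\to\Omega\Sigma W$ is $(2m-2)$-connected \cite[Theorem~6.61]{morel}.

\medskip
\item {\it $\PP^1$-suspension} \cite{abh}. The class of {\em weakly $S^{p,q}$-cellular} spaces contains $S^{p,q}\wedge W$ for every pointed space $W$, and is closed under colimits and cofiber extensions. Its members are $(p-q-1)$-connected. If $W$ is weakly $S^{p,q}$-cellular with $p-q\geq2$ and $q\geq2$, then the fiber of $W\to\Omega^{2,1}\Sigma^{2,1}W$ is weakly $S^{a,2q}$-cellular, where $a=\min(2p-1,\,p+2q-1)$. The functor $\Omega^{2,1}$ lowers connectivity by at most one. Iterating, if $W$ is weakly $S^{2n,n}$-cellular with $n\geq2$, the fiber of $W\to\Omega^\infty\Sigma^\infty W$ is $(2n-2)$-connected.

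\medskip
\item {\it Dimension.} A $(d-1)$-connected sheaf of spaces on the small Nisnevich site of $X$ has a global section \cite[\S3.7.7]{lurie}. Likewise, if $C\in\SH(X)$ is locally pulled back from a $(d+1)$-connective spectrum over $\kk$, then $[\one_X,C]=0$. For $W$ smooth over $\kk$, the spectrum $\Sigma^{2m,m}\Sigma^\infty W_+$ is $m$-connective \cite{morel2}.

\medskip
\item {\it Six operations} \cite{hoyois,cisinski}. Pullback along a smooth map $\rho$ has a left adjoint $\rho_\#$, which commutes with proper pushforward in cartesian squares. For a closed embedding $i$ with open complement $j$, there is a cofiber sequence $j_\#\one\to\one\to i_*\one$. For $\pi$ smooth and proper, $\pi_*\cong\pi_\#\Sigma^{-T_\pi}$. The functor $(w\colon W\to V)\mapsto w_*\one_W$ takes abstract blowup squares to cartesian squares.

\medskip
\item {\it Slices} \cite[\S\S2,4]{rso}. We have $s_0\one=H\ZZ$ and $s_1\one=\Sigma^{1,1}H\ZZ/2$, and the connecting map between them is reduction modulo $2$ followed by $\Sq^2$. For $j>0$, the slice $s_j\one$ is a finite sum of spectra $\Sigma^{i,j}H\Lambda$ with $i\geq j$ and $\Lambda$ finite.

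The spectrum $\kgl=f_0\mathrm{KGL}$ has $s_0\kgl=H\ZZ$ and $s_1\kgl=\Sigma^{2,1}H\ZZ$. The unit $\one\to\kgl$ induces the identity on $s_0$ and the Bockstein $\delta$ on $s_1$, so the first connecting map of $\kgl$ is $\delta\Sq^2$. On smooth quasi-projective varieties, $\kgl^{2j,j}=CK^j$, compatibly with Chern classes and pushforwards \cite{dl}.

\medskip
\item {\it Convergence} \cite[Theorem~4]{levine}. Given a bidegree and a bound on dimension, the homotopy sheaf of $f_j\one$ in that bidegree vanishes on all smooth varieties within the bound, for $j\gg0$. By Mayer--Vietoris and the descent spectral sequence, it follows that $[M,f_j\one]=0$ for $j\gg0$ whenever $M$ is the Thom spectrum of a virtual bundle on a smooth variety.

\medskip
\item {\it Finite coefficients.} For $\Lambda$ finite and $j\geq d$, the group $H^{i,j}(X,\Lambda)$ is isomorphic to \'etale cohomology in degree $i$ \cite{suslin}. Since $X$ is affine, it vanishes for $i>d$.
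\end{enumerate}

\end{document}
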